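\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{coro}[pro]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\lep}{|\log\ep|}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\np}{\nabla^\perp}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\se}{\sigma_\ep}
\newcommand{\m}{\mathsf m}
\newcommand{\h}{\mathsf h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Mean field limit of the Gorkov-Eliashberg equations]{Mean Field Limit of the Gorkov-Eliashberg Equations with Polynomially Many Vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

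\begin{document}

\begin{abstract}
We derive the mean-field equation of Chapman-Rubinstein-Schatzman and E from the time-dependent Ginzburg-Landau equations of superconductivity, for any diverging number $N$ of vortices up to a fixed power of $1/\ep$, where $\ep$ is the core size. Previous mean-field results for dissipative Ginzburg-Landau flows required $N\ll\lep\log\lep$.

We work on the torus and give the normal conductivity its physical size $\ep^2$. The drag on a vortex is then a constant determined by its core, and we justify the motion law predicted in this regime, for all times and with a polynomial error. The initial vortices must be of degree one and polynomially separated. The initial energy need not be well-prepared, and the limiting vorticity can be any nonnegative measure of finite energy.

We also show that, without gauge, the mean-field theorem known for $N=O(\lep)$ has no verbatim extension to $N\gg\lep$.
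\end{abstract}
\maketitle

\noindent{\bf keywords:} Ginzburg-Landau, Gorkov-Eliashberg, vortices, flux flow, mean-field limit.\\
{\bf MSC:} 35Q56, 35B25, 35K55, 82D55

\section{Introduction}

\subsection{Problem and background}
This paper concerns the limit $\ep\to0$ of the two-dimensional Gorkov-Eliashberg equations \cite{Sc,GE}
\begin{equation}\label{ge}
\p_tu-i\Phi u=\nab_A^2u+\frac{u}{\ep^2}(1-|u|^2),\qquad \se(\p_tA-\nab\Phi)=\np h+j,
\end{equation}
which govern the evolution of a type-II superconductor. Here $u$ is the complex order parameter, $A$ and $\Phi$ are the electromagnetic potentials, $\nab_A=\nab-iA$, and $\se$ is the normal conductivity. We write $X^\perp=(-X_2,X_1)$ and $\la z,w\ra=\mathrm{Re}(\bar zw)$. The magnetic field, supercurrent, vorticity and energy density are
$$h=\curl A,\quad j=\la iu,\nab_Au\ra,\quad \mu=\curl j+h,\quad e=\frac12|\nab_Au|^2+\frac{h^2}2+\frac{(1-|u|^2)^2}{4\ep^2}.$$
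Discarding the potentials leaves the parabolic Ginzburg-Landau equation
\begin{equation}\label{pgl}
\p_tu=\Delta u+\frac u{\ep^2}(1-|u|^2).
\end{equation}

A superconductor is in the mixed state for applied fields between $H_{c_1}\sim\lep$ and $H_{c_2}\sim\ep^{-2}$. Well inside this range, the number $N$ of vortices is of the order of the field. Chapman-Rubinstein-Schatzman \cite{CRS} and E \cite{E} proposed to describe the vortices by a density $\m$ solving
\begin{equation}\label{crs}
\p_t\m=\dv(\m\nab\h),\qquad-\Delta\h+\h=\m .
\end{equation}
The problem is to derive \eqref{crs} from \eqref{ge}.

For bounded $N$, the motion of the vortices was obtained by Lin \cite{Li} and Jerrard-Soner \cite{JS} for \eqref{pgl}, and in \cite{Sp,SS1,Ti,KS1} for \eqref{ge}. In these works the drag coefficient of a vortex is $\pi\lep$ to leading order. Gustafson-Sigal \cite{GS} treated \eqref{ge} for fixed $\ep$ and finitely many distant vortices.

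For unbounded $N$, the existing proofs concern the equation without gauge. Kurzke-Spirn \cite{KS2} reached $N\sim(\log\log\lep)^{1/4}$. Serfaty \cite{Se2} covered $N=O(\lep)$ by a modulated energy method. She found that the limit changes when $N\sim\lep$, and gave the formal computations for \eqref{ge}. Duerinckx-Serfaty \cite{DS} went up to $N\ll\lep\log\lep$, and left larger $N$ open. In terms of applied fields, all these results stay within a factor $\log\lep$ of $H_{c_1}$.

We prove a mean-field limit for \eqref{ge} in which $N$ may be a power of $1/\ep$. Three difficulties have to be overcome.
\begin{itemize}
\item When $N\gg\lep$, the self-energy $\pi N\lep$ of the vortices is negligible compared to the total energy. The latter could pay for the creation of far more than $N$ dipoles.
\item For the physical value of $\se$, the drag is of order one and depends on the core profile. Estimates of logarithmic precision do not detect it.
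\item Energy considerations only bound the distance between vortices from below by a quantity exponentially small in $N$, hence much smaller than $\ep$.
\end{itemize}

\subsection{Our setting and results}

\subsubsection{Scaling of the equation}
We work on $\T=\R^2/\mathbb Z^2$. The pair $(u,A)$ is periodic up to changes of gauge, with flux $\int_\T h=2\pi N$. We take
$$\se=\sigma\ep^2,\qquad\sigma>0\ \text{fixed}.$$
This says that electric fields are screened over a length comparable to the core size, as they are in the microscopic derivations of \eqref{ge}. It is the regime of the formal computations of the vortex velocity in \cite{Sc,GK,Do,PR,CR}, on which \cite{CRS} rests. Screening keeps $j$ almost divergence free for all the values of $N$ that we consider. This is why the transition found in \cite{Se2} at $N\sim\lep$ will not occur.

\subsubsection{Limiting equation}
Let $g>0$ be the Green function of $-\Delta+1$ on $\T$. For $a\in\T^N$ we set
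$$H_a=2\pi\sum_ig(\cdot-a_i),\qquad W(a)=2\pi^2\sum_{i\ne j}g(a_i-a_j).$$
Let $\Psi=f(\rho)e^{i\theta}$, in polar coordinates, be the degree one solution of $\Delta\Psi+\Psi(1-|\Psi|^2)=0$ in $\R^2$. For $l=1,2$, let $\Phi_l$ be the decaying solution of
\begin{equation}\label{Phi}
-\sigma\Delta\Phi_l+f^2\Phi_l=f^2\p_l\theta\quad\text{in }\R^2 .
\end{equation}
The drag coefficient is
$$\beta=\int_{\R^2}|\p_1\Psi-i\Phi_1\Psi|^2+\sigma|\nab\Phi_1|^2\in(0,\infty),$$
and the predicted motion law is $\beta\dot a_i=-\nab_iW(a)$.

As in \cite{De,Sch}, a weakly continuous family of nonnegative measures $\m(t)$, bounded in $H^{-1}$, is called a weak solution of \eqref{crs} if for all $\xi\in C^2(\T)$
\begin{equation}\label{weak}
\frac d{dt}\int\xi\,d\m=-\frac12\iint(\nab\xi(x)-\nab\xi(y))\cdot\nab g(x-y)\,d\m(x)\,d\m(y).
\end{equation}

\subsubsection{Method of proof}
Like \cite{KS2}, we pass through the system of point vortices. The gain is that every loss in our estimates is polynomial in $N$.

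Outside a small set of times, the dissipation rate is bounded by a small power of $1/\ep$, and $u$ almost solves the stationary equation. The use of such ``good times'' is classical, cf.~\cite{Se1,BOS}. At a good time we show that each core is polynomially close to $\Psi$, by making quantitative the Pohozaev identity of Mironescu \cite{Mi} (see also \cite{PaR}). This needs a bound on the energy in small discs only. Such a bound survives from one good time to the next, thanks to an $H^{-1}$ estimate on the electric field, and it is improved at each good time. This excludes nucleation.

We obtain the motion law by pairing the equations with the translation mode of the vortex, which is the solvability condition of the formal derivations. The time steps are so short that a vortex moves by much less than its own size. The induction is closed by a maximum principle for a Morrey-type norm of the point configuration, which keeps the points polynomially separated forever.

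\subsubsection{Well-posedness of the Cauchy problem}
In a Lorenz gauge, \eqref{ge} is a semilinear parabolic system. Smooth data have a global smooth solution, cf.~\cite{Du,DeS}, and the bound $|u|\le1$ is preserved. We only consider such solutions, and we write them in the gauge $\Phi=0$.

\subsubsection{Main results}
Points are said to be $d$-separated if their mutual distances are at least $d$.

\begin{theo}[Motion law]\label{th1}
There are absolute constants $0<\alpha<\gamma$ such that the following holds for all $\sigma>0$, $\ep<\ep_0(\sigma)$ and $N\ge1$. Let $a^0\in\T^N$ be $\ep^\alpha$-separated, and let $(u,A)$ be a solution of \eqref{ge} such that, at $t=0$,
\begin{gather}
|u|\le1,\qquad\int_\T e\le\ep^{-\alpha},\qquad\sup_x\int_{B(x,\ep^{2\alpha})}e\le\frac32\pi\lep,\label{A1}\\
\Big\|\mu-2\pi\sum_i\delta_{a_i^0}\Big\|_{H^{-2}}+\|j+\np h\|_{H^{-1}}\le\ep^{1/2}.\label{A2}
\end{gather}
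Then there is a Lipschitz curve $a:[0,\infty)\to\T^N$ with $a(0)=a^0$ such that, for every $t\ge0$, $a(t)$ is $\ep^\gamma$-separated and
\begin{gather}
\Big\|\mu-2\pi\sum_i\delta_{a_i}\Big\|_{H^{-3}}+\|h-H_a\|_{H^{-1}}+\|j+\np H_a\|_{H^{-2}}\le\ep^{10\gamma}\quad\text{at time }t,\label{C1}\\
\int_t^{t+1}\Big(\sum_i|\beta\dot a_i+\nab_iW(a)|+\|j+\np H_a\|_{L^1}\Big)\le\ep^{10\gamma}.\label{C2}
\end{gather}
\end{theo}

To our knowledge this law had not been proved even for bounded $N$.

Any $\ep^\alpha$-separated configuration with $N\le\ep^{-\alpha/3}$ is admissible. One takes the usual test configuration \cite[Section 7.3]{SS2}, in which $h$ is $H_{a^0}$ smoothed at scale $\ep$, and $|u|=1$, $j=-\np h$ outside the discs $B(a_i^0,\ep)$. One may then add to the phase of $u$ oscillations of wavelength $\ep$ with energy much larger than $N^2$. Thus \eqref{A1}--\eqref{A2} do not require the energy to be close to its minimal value.

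\begin{theo}[Mean-field limit]\label{th2}
Let $(u_\ep,A_\ep)$ satisfy the assumptions of Theorem \ref{th1}, with $N=N_\ep\to\infty$ and $W(a^0)=O(N^2)$. Then, along a subsequence, there is a global weak solution $(\m,\h)$ of \eqref{crs} such that for every $t\ge0$,
$$\frac1N(\mu_\ep,h_\ep,j_\ep)\Big(\frac{\beta t}{2\pi N}\Big)\to(\m,\h,-\np\h)(t)\quad\text{in the sense of distributions}.$$
The convergence of the current is strong in $L^1_{loc}([0,\infty)\times\T)$.

Assume in addition that \eqref{crs} has a solution $(\bar\m,\bar\h)$ with $\bar\h\in L^\infty(0,T;W^{2,\infty})$, and that $\frac{2\pi}N\sum_i\delta_{a_i^0}\rightharpoonup\bar\m(0)$ and $2W(a^0)/N^2\to\int|\nab\bar\h(0)|^2+\bar\h(0)^2$. Then $\m=\bar\m$ on $[0,T]$, and the whole family converges there.
\end{theo}

Given any $1\ll N\le\ep^{-\alpha/3}$, every nonnegative measure in $H^{-1}$ of mass $2\pi$ can occur as $\m(0)$: one discretizes a slowly mollified version of it. Vortex sheets are therefore included.

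\subsection{Other settings}

\subsubsection{Larger fields and bounded domains}
The exponent $\alpha$ is small, and we have not tried to optimize it. Our proof does not cover the whole range $N\ll1/\ep$. Nor does it treat boundaries, through which vortices may leave.

\subsubsection{The case without gauge}
For \eqref{pgl} in $\R^2$, with time measured in units of $\lep/N$, it was asked in \cite{Se2} whether the limit of $j_\ep/N$ for $N\gg\lep$ is given by
\begin{equation}\label{deg}
\p_tv=-2v\curl v.
\end{equation}
This was shown in \cite{DS} for $N\ll\lep\log\lep$, under a stronger preparation of the data. In this regime, the preparation assumed in \cite[Theorem 2]{Se2} amounts to
\begin{equation}\label{prep}
\int_{\R^2}|\nab u_\ep^0-iu_\ep^0Nv(0)|^2+\frac{(1-|u_\ep^0|^2)^2}{\ep^2}=o(N^2).
\end{equation}
Under that assumption alone the answer is negative.

\begin{pro}\label{neg}
Let $\lep\ll N\ll1/\ep$. There exist a smooth solution $v$ of \eqref{deg} on $[0,T]\times\R^2$, with $\curl v\ge0$ and $v=\nab\theta$ outside a compact set, and data $u^0_\ep$ satisfying \eqref{prep}, such that for some $t\in(0,T]$ the current $N^{-1}j_\ep(t\lep/N)$ of the solution of \eqref{pgl} does not converge to $v(t)$ in the sense of distributions.
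\end{pro}

Whether better prepared data lead to \eqref{deg} for larger $N$ remains open.

\medskip
Section \ref{s2} collects identities and a priori bounds, and Section \ref{s3} describes the solution at good times. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{s4} and \ref{s5}, and Proposition \ref{neg} in the appendix.

\section{Preliminaries}\label{s2}
We set
$$L=\lep,\quad M=\ep^{-\alpha},\quad P=M^K=\ep^{-\gamma},\quad r=P^{-2},\quad\Lambda=\ep^{-1/50},$$
where $K\ge48$ is the absolute constant of Lemma \ref{sep}. Constants $C$ depend at most on $\sigma$. We write $X\lesssim Y$ if $X\le P^cY$ for an absolute exponent $c$ \emph{independent of $\gamma$}. This notation is used finitely many times, so we can fix $\gamma$ so small that $P^{40}$ and all these factors $P^c$ are at most $\ep^{-1/1000}$. Then $\ep$ is taken small. In particular $L\le M$. Also $N\le M$, since $2\pi^2N^2\le\frac12\int h^2$.

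We write $B_R=B(0,R)$. We fix a smooth radial cut-off $0\le\chi\le1$, equal to $1$ on $B_{1/2}$ and supported in $B_1$.

\subsection{The radial vortex}
We recall from \cite{CEQ} that $f(0)=0$ and $f'>0$ on $[0,\infty)$, and that $1-f=O(\rho^{-2})$ and $\rho^3f'\to1$ at infinity. The following classification combines \cite{BMR} and \cite{Mi}.

\begin{pro}\label{class}
Let $U$ be a smooth solution of $\Delta U+U(1-|U|^2)=0$ in $\R^2$ with $\int(1-|U|^2)^2<4\pi$. Then $U$ is a constant of modulus one, or it is $e^{ic}\Psi(\cdot-y_0)$ or its conjugate for some $c,y_0$. Moreover $\int(1-f^2)^2=2\pi$.
\end{pro}

Equation \eqref{Phi} is solved by the Lax-Milgram lemma after subtracting $(1-\chi)\p_l\theta$. The function $\Theta_l=\p_l\theta-\Phi_l$ solves $\sigma\Delta\Theta_l=f^2\Theta_l$ away from $0$, so it decays exponentially, together with its gradient. Hence $|\Phi_l|\le C(1+\rho)^{-1}$ and $|\nab\Phi_l|\le C(1+\rho)^{-2}$. The field $\p_l\Psi-i\Phi_l\Psi=e^{i\theta}(\p_lf+if\Theta_l)$ is in $L^2\cap L^\infty$. Multiplying \eqref{Phi} by $\Phi_l$ and using rotational symmetry, we get
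\begin{equation}\label{beta}
\int_{\R^2}\la\p_m\Psi,\p_l\Psi-i\Phi_l\Psi\ra=\int_{\R^2}\p_mf\,\p_lf+f^2\p_m\theta\,\Theta_l=\beta\delta_{lm}.
\end{equation}

\subsection{Identities}
A dot denotes a time derivative. Let $p=\la iu,\dot u\ra$, and let $S$ be the stress-energy tensor
$$S_{lm}=\la(\nab_Au)_l,(\nab_Au)_m\ra-(e-h^2)\delta_{lm}.$$
Direct computations from \eqref{ge} with $\Phi=0$ give
\begin{gather}
p=\dv j=\se\dv\dot A,\label{gauss}\\
\p_t(j+A)=\nab p+V,\qquad V=2\la i\dot u,\nab_Au\ra+(1-|u|^2)\dot A,\label{dtj}\\
\p_te=-|\dot u|^2-\se|\dot A|^2+\dv\big(\la\dot u,\nab_Au\ra-h\dot A^\perp\big),\label{dte}\\
\dv S=\la\dot u,\nab_Au\ra-\se h\dot A^\perp.\label{dS}
\end{gather}
With $D(t)=\int_\T|\dot u|^2+\se|\dot A|^2$, we deduce from \eqref{dte}, \eqref{A1} and \eqref{ge} that
\begin{equation}\label{apriori}
\int_\T e\le M,\quad\int_0^\infty D\le M,\quad\|V\|_{L^1}\le C\sqrt{MD},\quad\|h\|_{H^1}\le C(\sqrt M+\ep\sqrt D).
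\end{equation}
Let $\Pi$ be the Fourier projection on frequencies at most $1/\ep$. We will use
\begin{equation}\label{four}
\|\Pi F\|_{H^{-1}}\le C\sqrt L\|F\|_{L^1},\qquad\|F-\Pi F\|_{H^{s-1}}\le C\ep\|F\|_{H^s}.
\end{equation}

We also need a version of the vorticity that is supported in the cores. Fix a smooth function $\omega$ on $[0,1]$ with $\omega(s)=1/s$ for $s\ge1/4$, and set
$$\tilde\jmath=\omega(|u|^2)j,\qquad\tilde\mu=\curl\tilde\jmath+h.$$
Where $|u|>1/2$, $\tilde\jmath$ equals $q:=j/|u|^2=\nab\arg u-A$, and so $\tilde\mu=0$ there. Since $|\tilde\jmath-j|\le C(1-|u|^2)|\nab_Au|$, \eqref{four} gives
\begin{equation}\label{jj}
\|\tilde\jmath-j\|_{H^{-1}}+\|\tilde\mu-\mu\|_{H^{-2}}\lesssim\ep.
\end{equation}
By \eqref{dtj}, $\p_t\tilde\mu$ is the curl of
$$2\omega\la i\dot u,\nab_Au\ra+\omega'\,(j\,\p_t|u|^2-p\nab|u|^2)+(1-\omega|u|^2)\dot A,$$
whose $L^1$ norm is at most $C\sqrt{MD}$. Therefore
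\begin{equation}\label{move}
\Big|\int_\T\xi\,(\tilde\mu(t')-\tilde\mu(t))\Big|\le C\sqrt M\,\|\nab\xi\|_{L^\infty}\int_t^{t'}\sqrt D .
\end{equation}

\subsection{A priori bounds}
The energy flux in \eqref{dte} involves $\dot A$, which may be of order $1/\ep$ in $L^2$. The next lemma uses that it is much smaller in $H^{-1}$.

\begin{lem}\label{flux}
For all $x\in\T$ and $0\le t\le t'\le t+P^{-38}$,
$$\int_{B(x,r)}e(t')\le\int_{B(x,2r)}e(t)+1.$$
Moreover $\|j+\np h\|_{H^{-2}}\le C\ep^{1/2}$ at all times.
\end{lem}

\begin{proof}
Differentiating $\se\dot A=\np h+j$ and using \eqref{gauss}--\eqref{dtj}, we find
$$\se\ddot A+\dot A=\np\curl\dot A+\se\nab\dv\dot A+V.$$
The operators $\np\curl$ and $\nab\dv$ are nonpositive Fourier multipliers. Hence $y=\|\Pi\dot A\|_{H^{-1}}$ satisfies $\se y'+y\le C\sqrt{LMD}$, and $\se y(0)\le\ep^{1/2}$ by \eqref{A2}. Integrating,
$$y(t)\le C\ep^{-3/2}e^{-t/\se}+z(t),\qquad\|z\|_{L^2(0,\infty)}+\ep\|z\|_{L^\infty(0,\infty)}\le CM\sqrt L.$$
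The last assertion follows, because $\|j+\np h\|_{H^{-2}}\le\se y+C\ep\|j+\np h\|_{H^{-1}}$ and the last norm is at most $C\sqrt M$.

Next, $\|\dot A\|_{H^{-1}}\le y+C\sqrt D$ by \eqref{four}. Multiply \eqref{dte} by $\zeta=\chi((\cdot-x)/2r)$, and note that $\|h\nab\zeta\|_{H^1}\le CP^4\|h\|_{H^1}$. By \eqref{apriori} and the Cauchy-Schwarz inequality, the increase of $\int\zeta e$ between $t$ and $t'$ is at most
$$CP^4\int_t^{t'}(y+\sqrt D)(\sqrt M+\ep\sqrt D)\le CP^4M^{3/2}\sqrt L\,(\ep^{1/2}+P^{-19})\le1.\qedhere$$
\end{proof}

\section{The solution at good times}\label{s3}
We call $t$ \emph{good} if $D(t)\le P^{40}$, and \emph{bad} otherwise. The set of good times is closed, and the bad times have measure at most $MP^{-40}$.

\subsection{Structure of the solution}

\begin{pro}\label{str}
There is an absolute constant $R_0$ with the following property. Let $t$ be a good time at which $\int_{B(x,r)}e\le\frac74\pi L$ for all $x$. Then there are $r/2$-separated zeros $b_1,\dots,b_n$ of $u(t)$, with $n\le M$, and signs $d_i=\pm1$, such that, setting
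$$H=2\pi\sum_id_ig(\cdot-b_i),\qquad\bar q=-\np H,\qquad\Omega_\ell=\T\setminus\bigcup_iB(b_i,\ell),$$
the following hold.
\begin{enumerate}
\item $|u|\ge0.99$ in $\Omega_{R_0\ep}$, and $u$ has degree $d_i$ on $\p B(b_i,R_0\ep)$.
\item For $2R_0\ep\le\ell\le r/8$,
$$\int_{\Omega_\ell}|q-\bar q|^2+|h-H|^2+|\nab|u||^2+\frac{(1-|u|^2)^2}{\ep^2}\lesssim\frac{\ep^2}{\ell^2}.$$
\item For each $i$ there is a gauge on $B(b_i,1/4)$ in which $\|A\|_{H^2}\lesssim1$ and
$$\|u(b_i+\ep\,\cdot)-\Psi\|_{H^2(B_{4\Lambda})}\le\ep^{1/7},$$
with $\Psi$ replaced by its conjugate if $d_i=-1$.
\end{enumerate}
\end{pro}

\begin{proof}
{\it Step 1: the cores.} By \eqref{apriori}, $\|h\|_{H^1}\le C\sqrt M$. On any disc $B(x_0,1/4)$ we may thus choose a gauge with $\dv A=0$ and $\|A\|_{H^2}\lesssim1$, hence $|A|\lesssim1$. Then $U(y)=u(x_0+\ep y)$ satisfies
\begin{equation}\label{U}
\Delta U+U(1-|U|^2)=F,\qquad\|F\|_{L^2}\lesssim\ep,\qquad\|\nab U\|_{L^2}\lesssim1.
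\end{equation}
Since $|U|\le1$, $U$ is bounded by $C$ in $H^2$ of unit discs.

Let $Q(x_0,R)=\frac12\int_{B_R}(1-|U|^2)^2$ and $R_*=\ep^{-0.99}$. Multiplying \eqref{U} by $y\cdot\nab U$ gives, for $R\le R_*$,
$$Q(x_0,R)\le R\int_{\p B_R}\Big(\frac12|\nab U|^2+\frac14(1-|U|^2)^2\Big)+\ep^{1/200}.$$
We divide by $R$ and integrate. Since $Q$ is nondecreasing in $R$ and $\|A\|_{L^2(B(x_0,\ep R_*))}\lesssim\ep^{0.01}$, we obtain
\begin{equation}\label{poh}
\int_{\ep s<|x-x_0|<\ep R}e\ge Q(x_0,s)\log\frac Rs-1\qquad(1\le s\le R\le R_*).
\end{equation}
In particular $Q(x_0,s)\le1.8\pi$ for fixed $s$ and small $\ep$. Along any sequence of solutions and base points with $\ep\to0$, a subsequence of $U$ therefore converges in $H^2_{loc}$ to one of the solutions in Proposition \ref{class}.

Fix $R_1\ge1$ with $f(R_1/2)>0.99$ and $\frac12\int_{B_{R_1}}(1-f^2)^2>0.99\pi$. Call a zero $b$ of $u$ a \emph{center} if $Q(b,R_1)\ge0.99\pi$ and $u$ has degree $\pm1$ on $\p B(b,3R_1\ep)$. By the above compactness, for small $\ep$ every point where $|u|<0.99$ is at distance less than $R_1\ep$ from a center.

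Suppose that two centers $b,b'$ are at distance $\ep\ell$, with $2R_1\le\ell\le r/(2\ep)$. Apply \eqref{poh} around each of them, between the radii $R_1$ and $\min(\ell/2,R_*)$. If $2\ell<R_*$, apply it also around $b$ between $2\ell$ and $R_*$, noting that $Q(b,2\ell)\ge1.98\pi$. These annuli are disjoint, so
$$\int_{B(b,r)}e\ge1.98\pi\log\frac{R_*}{4R_1}-3>\frac74\pi L,$$
a contradiction. A maximal $2R_1\ep$-separated family of centers is thus $r/2$-separated, and it satisfies item 1 with $R_0=3R_1$. Each center carries an energy at least $1$, so $n\le M$.

\smallskip
{\it Step 2: the outer estimate.} Let $k=h-H$ and $G=\tilde\jmath+\np h=\tilde\jmath-j+\se\dot A$. Then
\begin{equation}\label{k}
-\Delta k+k=\tilde\mu-2\pi\sum_id_i\delta_{b_i}-\curl G,
\end{equation}
and $\|G\|_{H^{-1}}\lesssim\ep$ by \eqref{jj}. The function $\tilde\mu$ is supported in the discs $B(b_i,R_0\ep)$. On each of them its integral is $2\pi d_i$ by Stokes' theorem, and its $L^1$ norm is at most $C$ by the $H^2$ bound on $U$. The oscillation of a function $\xi$ on such a disc is at most $C\ep\sqrt L\|\xi\|_{H^2}$. So the right-hand side of \eqref{k} is $\lesssim\ep$ in $H^{-2}$, and $\|k\|_{L^2}\lesssim\ep$.

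Let $\zeta$ be a cut-off equal to $1$ on $\Omega_\ell$, supported in $\Omega_{\ell/2}$, with $|\nab\zeta|\le C/\ell$. Testing \eqref{k} against $\zeta^2k$ gives
$$\|\zeta\nab k\|_{L^2}\le\|\zeta G\|_{L^2}+4\|k\nab\zeta\|_{L^2}.$$
On $\Omega_{\ell/2}$ we have $q-\bar q=G-\np k$ and $G=(1-|u|^2)q+\se\dot A$, with $1-|u|^2\le0.02$ and $|\bar q|\lesssim1/\ell$. Hence
$$\|\zeta(q-\bar q)\|_{L^2}\le0.04\,\|\zeta(q-\bar q)\|_{L^2}+2\|\zeta(1-|u|^2)\bar q\|_{L^2}+2\se\|\dot A\|_{L^2}+4\|k\nab\zeta\|_{L^2},$$
and $\|\zeta(q-\bar q)\|_{L^2}\lesssim\ep/\ell$.

Finally, multiply $\p_t|u|=\Delta|u|-|u||q|^2+\ep^{-2}|u|(1-|u|^2)$ by $\zeta^2(1-|u|)$. By Young's inequality,
\begin{multline*}
\int\zeta^2\Big(|\nab|u||^2+\frac{(1-|u|)^2}{\ep^2}\Big)\\ \le C\int\zeta^2\big(|q-\bar q|^2+\ep^2|\bar q|^4+\ep^2|\dot u|^2\big)+C\int|\nab\zeta|^2(1-|u|)^2\lesssim\frac{\ep^2}{\ell^2}.
\end{multline*}
This proves item 2.

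\smallskip
{\it Step 3: the inner estimate.} Take $x_0=b_i$. Up to conjugation we may assume $d_i=1$. Set $w=U/\Psi$, which has degree zero on the circles considered below. In $B(b_i,r/4)$ we have $|\bar q-\nab\arg(x-b_i)|+|A|\lesssim1$. So item 2 gives, for $2R_0\le s\le\ep^{-1/3}$,
$$\int_{B_{2s}\setminus B_s}|\nab w|^2+(1-|w|^2)^2\lesssim s^{-2}+\ep^2s^2\lesssim s^{-2}.$$
We can therefore choose $R\in[\ep^{-1/3},2\ep^{-1/3}]$ and $s\in[\ep^{-1/6},2\ep^{-1/6}]$ such that
\begin{equation}\label{circ}
\rho\int_{\p B_\rho}|\nab w|^2+(1-|w|^2)^2\lesssim\rho^{-2}\qquad\text{for }\rho=R\text{ and }\rho=s.
\end{equation}
By \eqref{U}, $w$ solves
$$\Delta w+2\frac{f'}f\p_\rho w+\frac{2i}{\rho^2}\p_\theta w+f^2w(1-|w|^2)=\frac F\Psi .$$
Following \cite{Mi}, we take the scalar product with $\rho\,\p_\rho w$ and integrate over $B_R\setminus\{0\}$:
$$\int_{B_R}2\rho\frac{f'}f|\p_\rho w|^2+\frac12(f^2+\rho ff')(1-|w|^2)^2=\mathcal B(0^+)-\mathcal B(R)+\int_{B_R}\Big\la\frac F\Psi,\rho\,\p_\rho w\Big\ra,$$
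where
$$\mathcal B(\rho)=\int_0^{2\pi}\Big(\frac{\rho^2}2|\p_\rho w|^2-\frac12|\p_\theta w|^2+\la i\p_\theta w,w\ra-\frac{\rho^2f^2}4(1-|w|^2)^2\Big)d\theta.$$
Since $U$ is smooth and $U(0)=0$, near the origin $w=c_1+c_2e^{-2i\theta}+O(\rho)$. The same expansion holds after applying $\p_\theta$, and $\p_\rho w$ is bounded. Hence $\mathcal B(0^+)=-4\pi|c_2|^2+4\pi|c_2|^2=0$.

On $\p B_R$ the function $\arg w$ is single-valued, so $\int\la i\p_\theta w,w\ra\,d\theta=\int(1-|w|^2)\p_\theta\arg w\,d\theta$. Thus $|\mathcal B(R)|\lesssim R^{-2}$ by \eqref{circ}. Using $\rho f'/f\ge C^{-1}(1+\rho)^{-2}$, $\rho/f\le C(1+\rho)$ and Young's inequality, we conclude that
$$\int_{B_R}\frac{|\p_\rho w|^2}{(1+\rho)^2}\lesssim R^{-2}+R^4\ep^2\lesssim\ep^{2/3},\qquad\text{hence}\qquad\int_{B_s}|\p_\rho w|^2\lesssim\ep^{1/3}.$$
By \eqref{circ}, after a constant change of gauge, $|w-1|\lesssim\ep^{1/6}$ on $\p B_s$. Integrating along rays,
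$$\int_0^{2\pi}|w(\rho,\theta)-1|^2d\theta\lesssim\ep^{1/3}\Big(1+\log\frac s\rho\Big)\qquad(\rho\le s).$$
So $\|U-\Psi\|_{L^2(B_{8\Lambda})}\lesssim\Lambda\ep^{1/6}$. Since $|\Delta(U-\Psi)|\le C|U-\Psi|+|F|$, the same bound holds in $H^2(B_{4\Lambda})$. Item 3 follows because $\frac16-\frac1{50}-\frac1{1000}>\frac17$.
\end{proof}

\subsection{Consequences on the energy and the force}

\begin{coro}\label{cor}
In the setting of Proposition \ref{str}, $\|j-\bar q\|_{L^1}\lesssim\ep^{1/2}$ and
\begin{equation}\label{mom}
\Big|\int_{B(b_i,R_0\ep)}(x-b_i)\,\tilde\mu\Big|\le C\ep^{8/7}.
\end{equation}
Assume moreover that $n=N$, that all $d_i=1$, and that the $b_i$ are $1/(2P)$-separated. Then
\begin{equation}\label{imp}
\int_{B(x,2r)}e\le\pi L+C\qquad\text{for all }x,
\end{equation}
and, whenever $|x_0-b_i|\le\ep$,
\begin{equation}\label{force}
\Big|\int\chi\Big(\frac{x-x_0}{\Lambda\ep}\Big)\la\dot u,\nab_Au\ra\,dx-\nab_iW(b)\Big|\lesssim\Lambda^{-1}.
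\end{equation}
\end{coro}

\begin{proof}
For the first bound, use item 2 with $\ell=\ep^{1/2}$, and note that the $L^1$ norms of $j$ and $\bar q$ on the discs $B(b_i,\ell)$ are $\lesssim\ell$. By item 3, $\tilde\mu$ is within $C\ep^{1/7}$ of a radial function in $L^1(B(b_i,R_0\ep))$. This gives \eqref{mom}.

For \eqref{imp}, let $b_i$ be the vortex closest to $x$. The magnetic energy in $B(x,2r)$ is at most $Cr\|h\|_{L^4}^2\le1$. By item 3, the rest of the energy in $B(b_i,\Lambda\ep)$ is at most $\pi\log\Lambda+C$. In $B(x,2r)$ we have $|\bar q|\le|\cdot-b_i|^{-1}+CNP$, and $NPr\le1$. So by item 2, the rest of the energy in $B(x,2r)\cap\Omega_{\Lambda\ep}$ is at most $\pi\log\frac1{\Lambda\ep}+C$.

For \eqref{force}, let $\chi_r=\chi((\cdot-x_0)/r)$ and $\bar S=\bar q\otimes\bar q-\frac12(|\bar q|^2-H^2)I$. By item 2, $\|S-\bar S\|_{L^1(\Omega_{r/8})}\lesssim\ep$. Also $\se\|h\dot A\|_{L^1}\lesssim\ep$. Hence \eqref{dS} gives
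$$\Big|\int\chi_r\la\dot u,\nab_Au\ra+\int\bar S\nab\chi_r\Big|\lesssim\ep.$$
The tensor $\bar S$ is divergence free away from the vortices. Near $b_i$ we write $\bar q=\nab\arg(x-b_i)+q_0$, with $q_0$ continuous. Since $g$ is even, $q_0(b_i)^\perp=2\pi\sum_{j\ne i}\nab g(b_i-b_j)$. Denoting by $\mathbf n$ the outer normal, we find
$$-\int\bar S\nab\chi_r=\lim_{s\to0}\int_{\p B(b_i,s)}\bar S\mathbf n=2\pi q_0(b_i)^\perp=\nab_iW(b).$$

It remains to bound $\int\zeta\la\dot u,\nab_Au\ra$, where $\zeta=\chi_r-\chi((\cdot-x_0)/\Lambda\ep)$ is supported in $\Omega_{\Lambda\ep/4}$. There
$$\la\dot u,\nab_Au\ra=\p_t|u|\,\nab|u|+p\,(q-\bar q)+p\,\bar q.$$
The first two terms contribute $\lesssim\Lambda^{-1}$ by item 2. For the third, we use \eqref{gauss} and integrate by parts:
$$\Big|\int\zeta p\,\bar q\Big|\le C\se\|\dot A\|_{L^2}\|\nab(\zeta\bar q)\|_{L^2}\lesssim\ep\cdot\frac1{\Lambda\ep}.\qedhere$$
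\end{proof}

\section{The motion law: proof of Theorem \ref{th1}}\label{s4}

\subsection{Separation of point vortices}
The following lemma only concerns the discrete system.

\begin{lem}\label{sep}
There is an absolute constant $K\ge48$ such that the following holds for $M$ large, $P=M^K$ and $N\le M$. Let $a:[0,T]\to\T^N$ be Lipschitz, $1/M$-separated at time $0$ and $1/(2P)$-separated at all times. Assume that $\epsilon_i=\beta\dot a_i+\nab_iW(a)$ satisfies $\int_J\sum_i|\epsilon_i|\le P^{-2}$ on all intervals $J\subset[0,T]$ of length at most $1$. Then $a$ is $1/P$-separated at all times.
\end{lem}

\begin{proof}
{\it Step 1: a pointwise inequality.} Let $\eta(z)=(1+|z|^2)^{-1/2}$. We claim that, for an absolute $C_0\ge1$,
\begin{multline}\label{ker}
\mathcal K(z,w):=\frac{(\nab\eta(z)-\nab\eta(w))\cdot(z-w)}{|z-w|^2}\\ \le-\eta(z)\eta(w)\big[1-C_0(1-\eta(z)^2)-C_0(1-\eta(w)^2)\big].
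\end{multline}
Assume $|z|\le|w|$. If $|w|\le1$, this follows from $\nab^2\eta=-I+O(|w|^2)$ on the segment $[z,w]$. If $|w|>1$, then $1-\eta(w)^2\ge\frac12$, so it suffices to check that $|\mathcal K|\le C\eta(z)\eta(w)$. This follows from $|\nab^2\eta|\le C\eta^3$ when $|z-w|\le(1+|w|)/2$, and from $|\nab\eta|\le\eta$ otherwise.

\smallskip
{\it Step 2: the maximal function.} Set $\delta=1/(12C_0)$, $K=4/\delta$, $s_0=2/P$, and
$$m(t,x,s)=\sum_i\eta\Big(\frac{\dist(a_i(t),x)}s\Big),\qquad\cM(t)=\max_{x\in\T,\ s\ge s_0}\Big(\frac{s_0}s\Big)^\delta m(t,x,s).$$
The function $\cM$ is Lipschitz. If two points are at distance at most $1/P$, then taking for $x$ their midpoint gives $\cM\ge2(1+\frac1{16})^{-1/2}>1.9$. So it suffices to show that $\cM\le1.9$.

Suppose $\cM(t)\ge3/2$, and let $(x,s)$ be a maximizer. Then $m\ge3/2$ and $(s/s_0)^\delta\le N\le P^{\delta/4}$, so that $s\le2P^{-3/4}$. At $t=0$ this would give $m\le1+2NMs<3/2$. Hence $\cM(0)<3/2$.

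Let $z_i\in[-\frac12,\frac12]^2$ represent $a_i(t)-x$, and set $\eta_i=\eta(z_i/s)$. The right derivative in $s$ at the maximizer is nonpositive, which reads $\sum_i\eta_i(1-\eta_i^2)\le\delta m$. With \eqref{ker} we get
\begin{equation}\label{vir}
\sum_{i\ne j}\mathcal K\Big(\frac{z_i}s,\frac{z_j}s\Big)\le-m^2+m+2C_0\delta m^2\le-\frac{m^2}6.
\end{equation}

{\it Step 3: the maximum principle.} Assume also that $\cM$ and $a$ are differentiable at $t$. Extending the $z_i$ continuously in time, the function $(s_0/s)^\delta\sum_i\eta(z_i/s)$ touches $\cM$ from below at $t$. So the two have the same derivative at $t$. We write
$$\beta\dot z_i=2\pi\sum_{j\ne i}\frac{z_i-z_j}{|z_i-z_j|^2}+w_i+\epsilon_i.$$
If $|z_i|\le1/4$, then $|w_i|\le CN$. Otherwise $|w_i|\le CNP$ and $s^{-1}|\nab\eta(z_i/s)|\le Cs$. Symmetrizing the double sum, and using \eqref{vir} and $s^2P\le1$, we obtain
$$\beta\frac d{dt}\sum_i\eta\Big(\frac{z_i}s\Big)\le-\frac{\pi m^2}{6s^2}+\frac{CN^2}s+P\sum_i|\epsilon_i|.$$
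Since $N^2s\to0$ and $(s_0/s)^\delta m^2\ge1$, this gives
$$\beta\cM'\le-1+P\sum_i|\epsilon_i|\qquad\text{a.e.\ on }\{\cM\ge3/2\}.$$
Over an interval of length $\tau$ contained in this set, $\beta\cM$ increases by at most $-\tau+(\tau+1)/P\le1/P$. Hence $\cM\le1.9$.
\end{proof}

\subsection{The induction}
Let $t_0=0$, and let $t_{k+1}$ be the first good time in $[t_k+\ep^{11/10},\infty)$. The steps $I_k=[t_k,t_{k+1}]$ have length at most $2MP^{-40}$. So \eqref{move} and \eqref{apriori} give
\begin{equation}\label{move2}
\Big|\int_\T\xi\,(\tilde\mu(t)-\tilde\mu(t_k))\Big|\le P^{-19}\|\nab\xi\|_{L^\infty}\qquad(t\in I_k).
\end{equation}
We construct $a$ on $[0,t_k]$ by induction on $k$, with $a(0)=a^0$ and the following properties.
\begin{itemize}
\item The configuration $a$ is $1/P$-separated on $[0,t_k]$.
\item $\int_{B(x,2r)}e(t_k)\le\frac32\pi L$ for all $x$.
\item If $k\ge1$, then $u(t_k)$ has exactly the vortices $a_1(t_k),\dots,a_N(t_k)$ in the sense of Proposition \ref{str}, all of degree one.
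\end{itemize}
For $k=0$ they hold by assumption. Suppose that they hold for $k$.

By Lemma \ref{flux}, Proposition \ref{str} applies at every good time $t\in I_k$. We use in \eqref{move2} nonnegative bump functions of radius $P^{-18}$, centered at a vortex of $u(t)$ or at a point $a_i(t_k)$. For $k=0$ we also use \eqref{A2} and \eqref{jj}. Both configurations are $r/2$-separated, and the error is $O(1/P)$. It follows that $u(t)$ has exactly $N$ vortices $b_i(t)$, all of degree one, and that after relabeling
\begin{equation}\label{match}
|b_i(t)-a_i(t_k)|\le P^{-18}.
\end{equation}
In particular Corollary \ref{cor} applies in full.

We set $a(t_{k+1})=b(t_{k+1})$ and interpolate linearly. Then $a$ is $1/(2P)$-separated on $I_k$, and $|\nab_iW(a)|\le CNP$ there. The third property holds at $t_{k+1}$, and so does the second, by \eqref{imp}. It remains to prove the first, for which we must estimate $\epsilon_i=\beta\dot a_i+\nab_iW(a)$.

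For $k=0$, \eqref{match} gives $\int_{I_0}|\epsilon_i|\le CP^{-18}$. For $k\ge1$, we use \eqref{move} with $\xi$ a component of $(x-a_i(t_k))\chi((x-a_i(t_k))/r)$. Together with \eqref{mom}, this yields for good $t\in I_k$
\begin{equation}\label{disp}
|b_i(t)-a_i(t_k)|\le C\sqrt M\int_{I_k}\sqrt D+C\ep^{8/7}.
\end{equation}
Call $I_k$, $k\ge1$, \emph{regular} if $\int_{I_k}D<\frac12P^{40}|I_k|$. The irregular steps have total length at most $2MP^{-40}$. On each of them, \eqref{disp} and $\ep^{8/7}\le|I_k|$ give
\begin{equation}\label{irr}
\int_{I_k}|\epsilon_i|\le P^2\int_{I_k}(1+\sqrt D).
\end{equation}

\subsection{The drag coefficient}

\begin{lem}\label{drag}
If $I=I_k$ is regular, then
$$\int_I|\epsilon_i|\le\ep^{1/100}|I|+P^2\int_{I\cap\{D>P^{40}\}}\sqrt D.$$
\end{lem}

\begin{proof}
All times in $[t_k+\ep^{11/10},t_{k+1})$ are bad, so $|I|\le2\ep^{11/10}$ and $\int_I\sqrt D\lesssim\ep^{11/10}$. We use the variable $y=(x-a_i(t_k))/\ep$. We apply, at all times of $I$, the change of gauge given by Proposition \ref{str} at time $t_k$. It does not depend on time, so we still have $\Phi=0$.

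Let $U$ and $\cA$ denote $u$ and $\ep A$ as functions of $y$. Norms are taken on $B_{2\Lambda}$. Since $\|\dot U\|_{L^2}^2+\sigma\|\dot\cA\|_{L^2}^2\le\ep^{-2}D$, we have
\begin{equation}\label{close}
\|U-\Psi\|_{L^2}+\|\cA\|_{L^2}\lesssim\ep^{1/10}\qquad\text{on }I.
\end{equation}
With $\chi_\Lambda=\chi(\cdot/\Lambda)$, define $Z=(Z_1,Z_2)$ by
$$Z_l(t)=\ep\int\chi_\Lambda\la U-\Psi,\p_l\Psi-i\Phi_l\Psi\ra-\sigma\cA\cdot\nab(\chi_\Lambda\Phi_l)\,dy.$$
Then $|\dot Z|\le C\sqrt D$ at all times. By \eqref{gauss}, $\sigma\dv\dot\cA=\la iU,\dot U\ra$, and so
\begin{equation}\label{Zdot}
\dot Z_l=\ep\int\chi_\Lambda\la\dot U,\p_l\Psi+i\Phi_l(U-\Psi)\ra\,dy.
\end{equation}

{\it Step 1: the solution at a good time $t\in I$.} Set $z=(b_i(t)-a_i(t_k))/\ep$. By \eqref{disp}, $|z|\lesssim\ep^{1/10}$. Proposition \ref{str} at time $t$ gives a real function $\psi$ such that
$$U=e^{i\psi}\tilde U,\quad\cA=\tilde\cA+\nab\psi,\qquad\|\tilde U-\Psi(\cdot-z)\|_{H^2}\le\ep^{1/7},\quad|\tilde\cA|\lesssim\ep.$$
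By \eqref{close}, $\|\nab\psi\|_{L^2}+\|(e^{i\psi}-1)\Psi\|_{L^2}\lesssim\ep^{1/10}$. Poincar\'e's inequality near the origin and the Sobolev embedding then give
$$\|e^{i\psi}-1\|_{H^1}+\|e^{i\psi}-1\|_{L^4}\lesssim\ep^{1/10}.$$

{\it Step 2: the value of $\dot Z$.} Since $\nab_\cA U=e^{i\psi}\nab_{\tilde\cA}\tilde U$, Step 1 yields $\|\nab_\cA U-\nab\Psi\|_{L^2}\lesssim\ep^{1/10}$. The integral in \eqref{force}, with $x_0=a_i(t_k)$, equals $\ep\int\chi_\Lambda\la\dot U,\nab_\cA U\ra\,dy$. Comparing it with \eqref{Zdot}, we find that at good times
\begin{equation}\label{Z1}
|\dot Z(t)-\nab_iW(b(t))|\lesssim\Lambda^{-1}.
\end{equation}

{\it Step 3: the value of $Z$.} We have $1-\cos\psi=\frac12|e^{i\psi}-1|^2$, and $\nab^2\Psi\in L^2(\R^2)$. So Step 1 also yields
$$U-\Psi=i\sin\psi\,\Psi-z\cdot\nab\Psi+\mathcal R_1,\qquad\cA=\nab\sin\psi+\mathcal R_2,$$
with $\|\mathcal R_1\|_{L^2}+\|\mathcal R_2\|_{L^1}\lesssim\ep^{1/7}$. We insert this into $Z_l/\ep$. The remainders contribute $\lesssim\ep^{1/7}$. By \eqref{beta}, the term in $z$ contributes $-\beta z_l+O(|z|\Lambda^{-2})$. By \eqref{Phi}, the terms in $\sin\psi$ contribute
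$$\int\sin\psi\,\big(\chi_\Lambda f^2\Theta_l+\sigma\Delta(\chi_\Lambda\Phi_l)\big)=\sigma\int\sin\psi\,\big(2\nab\chi_\Lambda\cdot\nab\Phi_l+\Phi_l\Delta\chi_\Lambda\big),$$
which is $\lesssim\ep^{1/10}\Lambda^{-2}$ in absolute value. Using this at $t_k$ and $t_{k+1}$, we get
\begin{equation}\label{Z2}
\big|Z(t_{k+1})-Z(t_k)+\beta\big(a_i(t_{k+1})-a_i(t_k)\big)\big|\lesssim\Lambda^{-1}|I|.
\end{equation}

{\it Step 4: conclusion.} By \eqref{disp}, the configurations $a(t)$ and $b(t)$ differ from $a(t_k)$ by $\lesssim\ep^{11/10}$. Hence so do the corresponding values of $\nab_iW$. At bad times, $|\dot Z|+|\nab_iW(a)|\le P^2\sqrt D$. We integrate \eqref{Z1} over the good times and compare with \eqref{Z2}. Since $\dot a_i$ is constant on $I$, the lemma follows.
\end{proof}

\subsection{End of the proof}
Let $\mathcal S$ be the union of the bad times and of the irregular steps. Then $|\mathcal S|\le3MP^{-40}$, so $\int_{\mathcal S}(1+\sqrt D)\le P^{-19}$ by \eqref{apriori}. Summing \eqref{irr} and Lemma \ref{drag} over the steps and over $i$, we obtain
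\begin{equation}\label{fin}
\int_J\sum_i|\epsilon_i|\le N\big(CP^{-18}+P^{-17}+2\ep^{1/100}\big)\le P^{-15}
\end{equation}
for every interval $J\subset[0,t_{k+1}]$ of length at most $1$. Lemma \ref{sep} then shows that $a$ is $1/P$-separated on $[0,t_{k+1}]$. This closes the induction. Since $t_k\to\infty$, the curve $a$ is defined for all times.

By \eqref{jj}, \eqref{move2}, \eqref{match} and the description of $\tilde\mu(t_k)$, we have $\|\mu-2\pi\sum_i\delta_{a_i}\|_{H^{-3}}\le P^{-16}$ at all times. The rest of \eqref{C1} follows from Lemma \ref{flux} and
$$(-\Delta+1)(h-H_a)=\mu-2\pi\sum_i\delta_{a_i}-\curl(j+\np h).$$
At good times, Corollary \ref{cor} and \eqref{match} give $\|j+\np H_a\|_{L^1}\le P^{-16}$. At bad times this norm is at most $CM$. Together with \eqref{fin}, this proves \eqref{C2} and Theorem \ref{th1}. \qed

\section{The mean-field limit: proof of Theorem \ref{th2}}\label{s5}
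The argument follows the methods of \cite{De,Sch} and \cite{D,Se3} for point particles; see also \cite{JQWZ} for recent refinements. We give it because our points only solve the discrete system approximately.

From now on $t$ is the rescaled time, and $\nu=\frac{2\pi}N\sum_i\delta_{a_i}$. By \eqref{C2}, for every $T$,
\begin{equation}\label{ode}
\dot a_i=-\int_{y\ne a_i}\nab g(a_i-y)\,d\nu(y)+\tilde\epsilon_i,\qquad\int_0^T\sum_i|\tilde\epsilon_i|\le CP^{-10}.
\end{equation}
The first term on the right is at most $CP$, by separation. So the errors contribute $o(1)$ in all the computations below. We write $\iint_{\ne}$ for integrals off the diagonal.

\subsection{Compactness}
By \eqref{ode}, $\iint_{\ne}g(x-y)\,d\nu\,d\nu=2W(a)/N^2$ is nonincreasing up to $o(1)$, hence bounded on $[0,T]$. Since $g>0$ has a logarithmic singularity,
\begin{equation}\label{nc}
\nu\otimes\nu\,\{|x-y|\le s\}\le\frac C{|\log s|}+\frac CN\qquad(0<s<1/2).
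\end{equation}
After symmetrization, \eqref{ode} gives \eqref{weak} for $\nu$, with $\iint_{\ne}$ in place of $\iint$ and with an error $o(1)$ in $L^1(0,T)$. The kernel in \eqref{weak} is bounded, and continuous off the diagonal. By Ascoli's theorem, along a subsequence $\nu(t)\rightharpoonup\m(t)$ for all $t$, and \eqref{nc} allows us to pass to the limit in \eqref{weak}.

Truncating $g$ shows that $\iint g\,d\m\,d\m\le\liminf\iint_{\ne}g\,d\nu\,d\nu$. So $\m$ is bounded in $H^{-1}$ and is a weak solution. The stated convergences follow from \eqref{C1}--\eqref{C2}, since $\nab g*\nu\to\nab g*\m$ in $L^1(\T)$.

\subsection{The Gronwall argument}
Let $(\bar\m,\bar\h)$ be as in the statement. Then $\bar\m$ is bounded, and $\bar\h$ is $C^1$ in $(t,x)$. Set
$$\mathcal F=\iint_{\ne}g(x-y)\,d(\nu-\bar\m)^{\otimes2},\qquad X(x)=\int_{y\ne x}\nab g(x-y)\,d(\nu-\bar\m)(y).$$
By assumption $\mathcal F(0)\to0$. From \eqref{ode} and \eqref{crs}, up to an error $o(1)$ in $L^1(0,T)$,
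\begin{align*}
\frac12\frac{d\mathcal F}{dt}&=-\int|X|^2d\nu-\int X\cdot\nab\bar\h\,d(\nu-\bar\m)\\
&\le-\frac12\iint_{\ne}(\nab\bar\h(x)-\nab\bar\h(y))\cdot\nab g(x-y)\,d(\nu-\bar\m)^{\otimes2}.
\end{align*}
We integrate in time and let $\ep\to0$, using \eqref{nc} again. Let $k=\h-\bar\h$. On the left, $\liminf\mathcal F(t)\ge\int|\nab k|^2+k^2$. On the right, the limit of the last expression is
$$-\int\nab\bar\h\cdot\nab k\,(k-\Delta k)=-\int\nab^2\bar\h:\nab k\otimes\nab k+\frac12\int\Delta\bar\h\,(|\nab k|^2+k^2).$$
This identity is justified by mollifying $\m-\bar\m$, which is in $H^{-1}$ and has no atoms. Thus $\|k(t)\|_{H^1}^2\le C_{\bar\h}\int_0^t\|k\|_{H^1}^2$, and $k=0$ by Gronwall's lemma. Since the limit is unique, the whole family converges. \qed

\appendix
\section{Proof of Proposition \ref{neg}}
The point is that the flow of \eqref{deg} is discontinuous in $L^2$. We use the coordinates $s=|x|^2/2$ and $\theta$, and identify vector fields with $1$-forms.

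Let $\varphi(s)$ be smooth and nondecreasing, equal to $0$ for $s\le1$ and to $1$ for $s\ge4$. Let $b\in C_c^\infty(1,4)$ satisfy $0\le b\le\varphi'$. On the cylinder $(s,y)\in\R\times\R/2\pi\mathbb Z$, set $Y=(\varphi,-b\sin y)$. The first order equation
$$\p_t\kappa=-2\kappa\dv(\kappa Y),\qquad\kappa(0)=1,$$
has a smooth solution on some interval $[0,T]$, by the method of characteristics, and $\kappa=1$ for large $s$. For every integer $n\ge1$,
$$v^n=\kappa(t,s,n\theta)\Big(\varphi\,d\theta+\frac bn\sin(n\theta)\,ds\Big)$$
has curl equal to $\dv(\kappa Y)(t,s,n\theta)$, and so solves \eqref{deg}. Its curl is initially $\varphi'-b\cos n\theta\ge0$. It stays nonnegative, since it obeys a continuity equation.

Let $v^\infty=\kappa_0\varphi\,d\theta$ be the solution obtained for $b=0$, and now take $b\not\equiv0$. Then $\|v^n(0)-v^\infty(0)\|_{L^2}\to0$, while $v^n(t)\rightharpoonup\bar\kappa\varphi\,d\theta$, where $\bar\kappa$ is the average of $\kappa$ in $y$. At $t=0$,
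$$\p_t\kappa=-2\dv Y,\qquad\p_t^2\kappa=4(\dv Y)^2+4\dv(Y\dv Y).$$
Averaging in $y$, we find $\bar\kappa-\kappa_0=b^2t^2+O(t^3)$. So there are a time $t>0$ and a test field $\xi$ such that $\lim_n\int\xi\cdot v^n(t)\ne\int\xi\cdot v^\infty(t)$.

For each $n$, choose data $u_\ep^{0,n}$ with $|u^{0,n}_\ep|\le1$ which satisfy \eqref{prep} for $v^n(0)$. This is the standard construction recalled after Theorem 2 in \cite{Se2}; the self-energy $O(N\lep)$ is $o(N^2)$ here. Let $j_\ep^n$ be the corresponding current at time $t\lep/N$.

If $N^{-1}\int\xi\cdot j^n_\ep\not\to\int\xi\cdot v^n(t)$ for some $n$, we are done. Otherwise, let $n=n(\ep)$ tend to infinity slowly enough. The data $u_\ep^{0,n(\ep)}$ then satisfy \eqref{prep} for $v^\infty(0)$, and
$$\frac1N\int\xi\cdot j_\ep^{n(\ep)}\to\lim_n\int\xi\cdot v^n(t)\ne\int\xi\cdot v^\infty(t).$$
So the proposition holds with $v=v^\infty$. \qed

\end{document}
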